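\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\E}{\mathcal E}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Thinness and Galois Conjugation]
{Thin Monodromy Groups with Arithmetic Galois Conjugates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 22E40; Secondary 14D05, 14D07}

\begin{abstract}
We construct a geometric local system of orthogonal type, defined over a number field, whose monodromy group is a higher rank arithmetic group for one complex embedding of the field and is thin for most of the others. We also construct a symplectic example. Thus arithmeticity of monodromy is not an algebraic property of a family of varieties.
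\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\ra B$ be a smooth projective morphism to a smooth curve, defined over $\Qb\subset\C$. Suppose that an algebraic cycle on $X\times_BX$ acts on $\bigoplus_iR^if_*\Q$ as an idempotent whose image $V$ lies in one degree $w$. We then call $V$ a {\it geometric local system of weight $w$}. Its monodromy group $\Gamma$ preserves a lattice and a non-degenerate form $h$, which is symmetric if $w$ is even and alternating if $w$ is odd. One calls $\Gamma$ {\it arithmetic} or {\it thin} according as its index in the group of integral points of its Zariski closure is finite or infinite.

The problem of telling the two cases apart goes back to Griffiths and Schmid \cite{GS}, and was emphasised by Sarnak \cite{Sar}. Most of the work on it concerns the hypergeometric groups of Beukers and Heckman \cite{BH}. Thin groups were found in \cite{FMS} and \cite{BT}, and arithmetic symplectic groups in \cite{SV}. Venkataramana \cite{Ve2} obtained an infinite family of arithmetic groups of orthogonal type and higher rank. The symplectic groups of degree six have now all been decided (see \cite{RTTW}).

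Several general sufficient conditions are known on each side. The condition for arithmeticity in \cite{SV} is read off from the local exponents of the differential equation. The conditions for thinness due to Filip \cite{Fi} and to Yu and Zhang \cite{YZ} prescribe the Hodge numbers and require a component of the Kodaira--Spencer map to be an isomorphism. These conditions are {\it algebraic}: they are unchanged when an automorphism $\sigma$ of $\Qb$ is applied to the equations of the family. It is natural to look for an algebraic condition which is both necessary and sufficient.

We show that there is no such condition. Write $V^\sigma$ for the local system on $B^\sigma$ obtained by applying $\sigma$ to the family and to the cycle, and $\Gamma^\sigma$ for its monodromy group.

\begin{theorem}\label{main}
Let $\delta>0$. There exist a number field $K\subset\C$, a smooth projective curve $B$ over $K$, and a geometric local system $V$ of weight $6$ on $B$, defined over $K$, with the following properties.
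\begin{enumerate}
\item For every embedding $\sigma:K\ra\C$, the identity component of the Zariski closure of $\Gamma^\sigma$ is the special orthogonal group of $V^\sigma$. The signature $(p,q)$ is independent of $\sigma$, and $p,q\geq2$.
\item For the given embedding of $K$, the group $\Gamma$ is arithmetic.
\item For more than $(1-\delta)[K:\Q]$ of the embeddings $\sigma$, the monodromy representation of $\pi_1(B^\sigma)$ is faithful and Anosov, and $\Gamma^\sigma$ is thin.
\end{enumerate}
The same holds in weight $5$, with symplectic groups of rank at least two in place of orthogonal groups.
\end{theorem}

\begin{remark}
The systems $V$ and $V^\sigma$ have the same Hodge numbers. Their Gauss--Manin connections, with the Hodge filtrations, differ only by an automorphism of the field of constants. The groups $\Gamma$ and $\Gamma^\sigma$ have conjugate closures in $GL_n$ of the finite adeles (Lemma \ref{compare}). Nevertheless $\Gamma$ has property (T), while $\Gamma^\sigma$ is a surface group.

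Serre \cite{Ser} showed that conjugate varieties can have different fundamental groups. Here the two bases are homeomorphic, and it is the image of the fundamental group which changes. We know of no earlier example in which conjugation changes arithmeticity. Conjugating the family should not be confused with conjugating the matrix entries of a representation; the latter does not change the abstract group.
\end{remark}

\begin{remark}
Hypergeometric systems are obtained by repeated convolution on the projective line \cite{Ka2}. Our systems are obtained by three convolutions on curves of higher genus. They are not hypergeometric, and the theorem does not decide any open hypergeometric case. Their rank is large and we do not estimate it. We do not know whether there is an example of weight one.
\end{remark}

\subsection{Description of the Proof}
To a local system $W$ on a compact curve $C$ we attach a convolution $\E*W$. This is the homology of a Kodaira--Parshin family of covers of $C$, with coefficients in $W$. We prove two general results about it. If $W$ is irreducible and its monodromy representation has a kernel, then a suitable convolution on a sufficiently deep cover of $C$ is arithmetic (Proposition \ref{arith}). If instead $W$ satisfies an Anosov condition, then so does every convolution on a cover with no short closed geodesics (Proposition \ref{thin}).

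It remains to find a geometric $W$ which is not faithful but has Anosov conjugates. We obtain it from the convolution of the uniformising local system of a Shimura curve. A computation with traces shows that this convolution has a kernel when the curve contains a particular small pair of pants (section \ref{shimura}). Using a theorem of Faltings, we find a cover which contains this pair of pants, although most of its Galois conjugates have no short closed geodesics (Proposition \ref{systole}). Proposition \ref{thin} applies to those conjugates.

The proof of Proposition \ref{arith} uses unipotent generators, as in \cite{Ve2}. It adapts the work of Looijenga \cite{Lo}, of Grunewald, Larsen, Lubotzky and Malestein \cite{GLLM}, and of Salter and Tshishiku \cite{ST} on coefficients with finite monodromy. For such coefficients, the Zariski closures for Kodaira--Parshin families are studied in \cite{LLS}.

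\section{Preliminary Results}

\subsection{Conjugate local systems}

\begin{notation}
From now on a {\it curve} is a smooth connected projective curve over $\Qb$ of genus at least two. We regard it as a hyperbolic surface. Its {\it systole} is the length of a shortest closed geodesic. A {\it cover} is connected, finite and \'etale. A local system is {\it faithful} if its monodromy representation is injective. It is {\it strongly irreducible} if it is absolutely irreducible on every cover.
\end{notation}

\begin{lemma}\label{compare}
Let $V$ be a geometric local system on $B$, and let $\sigma\in\Gal(\Qb/\Q)$. Then $V$ and $V^\sigma$ have the same Hodge numbers, and their monodromy groups have conjugate closures over the finite adeles. If the identity component of the Zariski closure is $Sp(V)$ or $SO(V)$, then the corresponding statement holds for $V^\sigma$, with the same signature in the orthogonal case.
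\end{lemma}

\begin{proof}
The Hodge numbers are ranks of the cycle acting on the Hodge cohomology of a fibre, so $\sigma$ preserves them. They determine the signature. The \'etale fundamental groups and the \'etale cohomology sheaves of the two families are identified by $\sigma$. This gives the statement about closures. In particular the two Zariski closures have the same dimension. As each lies in the isometry group of a polarisation, the last statement follows.
\end{proof}

\subsection{The convolution}

\begin{notation}
Let $C$ be a curve and $y\in C$. A {\it twist} at $y$ is a rank two local system $E$ on $C-y$, with structure group $O_2(\Z)$ and with monodromy $-1$ around $y$. For example, the matrices
\[d_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad d_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}\]
have commutator $-1$. We get a twist by sending the first two standard generators of $\pi_1(C-y)$ to $d_1,d_2$ and the others to $1$.

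A {\it family of twists} consists of a cover $\pi:B\ra C$ and an $O_2(\Z)$-local system $\E$ on the complement of the graph of $\pi$ in $B\times C$, with monodromy $-1$ around the graph. If $W$ is a local system on $C$ over $\Q$ or $\R$, its {\it convolution} $\E*W$ is the local system on $B$ with fibres
\[(\E*W)_b=H_1(C-\pi(b),\,W\otimes\E_b).\]
Since the local monodromy is $-1$, this space is also the Borel--Moore homology $H_1^{BM}$ and the cohomology $H^1$, and the other degrees vanish. A non-degenerate symmetric form on $W$ gives a non-degenerate alternating intersection form on $\E*W$, and vice versa.
\end{notation}

\begin{lemma}\label{geometric}
Every twist is a member of a family of twists. If $W$ is geometric of weight $w$, then $\E*W$ is geometric of weight $w+1$. Moreover $(\E*W)^\sigma=\E^\sigma*W^\sigma$ for a family of twists $\E^\sigma$ on $C^\sigma$.
\end{lemma}

\begin{proof}
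The first statement is the Kodaira--Parshin construction. The fundamental group of the complement of the diagonal in $C\times C$ is an extension of $\pi_1(C)$ by $F=\pi_1(C-y)$. Let $N\subset F$ be the kernel of the twist and let $N'$ be its normaliser, which has finite index. The group $N'/N$ is an extension of a surface group by $F/N$. The centraliser of $F/N$ in it has finite index, and is a central extension of a surface group by a finite group. Such an extension splits over a subgroup $\pi_1(B)$ of finite index. The preimage of $\pi_1(B)$ in $N'/N$ is then $(F/N)\times\pi_1(B)$, and the first projection defines $\E$.

Let $S\ra B\times C$ be the branched $O_2(\Z)$-cover defined by $\E$. It is defined over $\Qb$, and $S\ra B$ is smooth and projective. The system $\E$ is cut out of the direct image of $\Q$ by an idempotent $e\in\Q[O_2(\Z)]$. Suppose that $W$ is defined by $f:X\ra C$ and a cycle $z$. By the Leray spectral sequence, the image of $e$ in the degree $j+1$ cohomology of the family $X\times_CS\ra B$ is $\E*R^jf_*\Q$. Hence the product of $z$ and $e$ cuts out $\E*W$. The cover $S^\sigma$ again has inertia group $\{\pm1\}$ along the graph, and it defines $\E^\sigma$.
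\end{proof}

\subsection{Expanding local systems}

\begin{notation}
Let $\phi_t$ be the geodesic flow on the unit tangent bundle $T^1C$. A {\it rate} is a continuous positive function $\omega$ on $T^1C\times\R$ such that
\[\omega(x,s+t)=\omega(x,s)\,\omega(\phi_sx,t),\qquad \omega(x,t)\geq ce^{\epsilon t}\quad(t\geq0),\]
for some $c,\epsilon>0$. Give the real bundle of $W$ a continuous norm, and let $\tau_t$ be parallel transport along $\phi_t$.

We say that $W$ is {\it expanding of index $k\geq1$} if, for some rate $\omega$, the linear flow $\omega^{-1}\tau_t$ is hyperbolic with unstable bundle of rank $k$. That is, there are a continuous invariant splitting $W^u\oplus W^s$ over $T^1C$, with $W^u$ of rank $k$, and constants $c',\epsilon'>0$ such that for $t\geq 0$
\[\|\tau_t|_{W_x^s}\|\leq c'e^{-\epsilon't}\omega(x,t),\qquad
\|\tau_{-t}|_{W_x^u}\|\leq c'e^{-\epsilon't}\omega(x,-t).\]
This splitting is dominated. For the self-dual systems which occur below both summands are non-zero, so the representation is Anosov in the sense of \cite{Lab}.
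\end{notation}

\begin{lemma}\label{expanding}
An expanding local system is faithful. Every lift $U$ to $SL_2(\R)$ of the uniformising representation of $C$ is expanding of index one. If $W$ is expanding of index two, then $\wedge^2W$ is expanding of index one.
\end{lemma}

\begin{proof}
The monodromy along any closed geodesic has an eigenvalue of modulus greater than one on $W^u$. This proves the first statement. For the second, take $\omega=e^{t/4}$. For the third, let $\lambda(x,t)$ be the norm of $\tau_t$ on the line $\wedge^2W_x^u$. It grows exponentially in $t$. The norm of $\tau_t$ on $(W^u\wedge W^s)\oplus\wedge^2W^s$ is exponentially smaller than $\lambda$. So we may use the rate $e^{-\eta t}\lambda(x,t)$ with $\eta>0$ small.
\end{proof}

\section{Arithmeticity of the Convolution}

\begin{proposition}\label{arith}
Let $W$ be a geometric local system on a curve $C_0$ which is strongly irreducible and not faithful. Then there is a cover $C_1$ of $C_0$ with the following property. Every cover $C$ of $C_1$ carries a family of twists $\E$ such that the monodromy group of $V=\E*W$ is commensurable with $G(\Z)$. Here $G$ is $Sp(V)$ or $SO(V)$, and its $\Q$-rank is at least two.
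\end{proposition}

We use the following theorem of Tits, Vaserstein, Raghunathan and Venkataramana (\cite{Ra}, \cite{Ve1}; it is also stated in \cite{Ve2}).

\begin{theorem}\label{tits}
Let $G$ be an absolutely almost simple group over $\Q$ of $\Q$-rank at least two. Let $N,N^-$ be the unipotent radicals of two opposite proper parabolic $\Q$-subgroups. Any subgroups of finite index in $N(\Z)$ and $N^-(\Z)$ together generate a subgroup of finite index in $G(\Z)$.
\end{theorem}

We also use Scott's theorem \cite{Sc}. It says that finitely generated subgroups of a surface group are separable, and that a compact subset of the corresponding covering surface embeds in an intermediate finite cover.

\subsection{The choice of the twist}
The kernel of the monodromy of $W$ is a non-trivial normal subgroup of $\pi_1(C_0)$, so it contains a free group of rank two. The compact core of the corresponding covering surface has a finite cover of genus at least two. By Scott's theorem this embeds in a cover $C_1$ of $C_0$. Therefore every cover $C$ of $C_1$ contains two disjoint one-holed tori $T,T'$ on which $W$ is trivial.

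Take $y\in T'$. Let $E$ be the twist which is trivial outside $T'$ and sends the two generators of $T'$ to $d_1,d_2$. Extend it to a family $\E$, and put $M=W\otimes E$. The image of $\pi_1(C-y)$ in $GL(W)\times O_2(\Z)$ is the product of its two projections. Hence $M$ is absolutely irreducible. It is trivial on $T$, and we write $M_0$ for its space of sections there.

Let $a,b$ be simple closed curves in $T$ which meet once. Let $C'$ be the surface obtained by replacing $T$ with a disc, and put $\pi'=\pi_1(C'-y)$. The fibre of $V$ decomposes as
\[H_1(C-y,M)=(a\otimes M_0)\oplus V'\oplus(b\otimes M_0),\qquad V'=H_1(\pi',M_0)\neq0.\]
The outer summands are isotropic and dual to each other, and $V'$ is the orthogonal complement of their sum. Thus $G$ has $\Q$-rank at least $\dim M_0\geq2$. It is absolutely almost simple, since $\dim V\geq6$.

Let $N$ and $N^-$ be the unipotent radicals of the stabilisers of $a\otimes M_0$ and $b\otimes M_0$. Taking the $V'$-component of the image of $b\otimes m$ identifies $N/[N,N]$ with $\Hom(M_0,V')$.

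\subsection{Sliding a handle}
Consider the orientation preserving homeomorphisms of $(C,y)$ which preserve $M$, with its lattice and form, up to isomorphism. The isomorphism is unique up to sign. Let $\Delta$ be the group of all the resulting isometries of $H_1(C-y,M)$.

\begin{lemma}\label{slide}
The group $\Delta$ is commensurable with $G(\Z)$.
\end{lemma}

\begin{proof}
View $C$ as $C'$ with two small discs removed and a tube attached. We arrange that $a$ is the boundary of the first disc and that $b$ runs once through the tube. Let $R$ be the kernel of $\pi'\ra GL(M_0)$. For $\gamma\in R$, drag the first disc around a loop representing $\gamma$ which avoids the second disc. This gives a homeomorphism $f_\gamma$ of $(C,y)$.

Collapsing the tube to an arc maps $C-y$ to a space $Y$ with fundamental group $\pi'*\langle b\rangle$. The system $M$ comes from $Y$, and $H_1(Y,M)$ is the quotient of $H_1(C-y,M)$ by $a\otimes M_0$. With suitable orientations, $f_\gamma$ acts on $\pi_1(Y)$ by fixing $\pi'$ and sending $b$ to $b\gamma$. So $f_\gamma$ preserves $M$. On $H_1(Y,M)$ it fixes $V'$ and sends $b\otimes m$ to $b\otimes m+\gamma\otimes m$. By duality it fixes $a\otimes M_0$. It therefore defines an element of $\Delta\cap N$, whose image in $\Hom(M_0,V')$ is
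\[s_\gamma:m\mapsto\gamma\otimes m.\]

For $g\in\pi'$ we have $s_{g\gamma g^{-1}}=s_\gamma\circ g^{-1}$. By Burnside's theorem, the span of the $s_\gamma$ is a right $\End(M_0)$-module. It is thus $\Hom(M_0,V'')$, where $V''$ is the image of $H_1(R,M_0)$ in $V'$. The five term exact sequence gives
\[V'/V''=H_1(\pi'/R,M_0).\]
This vanishes, because the loop around $y$ gives a central element of $\pi'/R$ which acts by $-1$. Hence $\Delta\cap N$ spans $N/[N,N]$, and so has finite index in $N(\Z)$.

A homeomorphism supported in $T$ which takes $a,b$ to $b,-a$ conjugates $N$ to $N^-$. The lemma now follows from Theorem \ref{tits}.
\end{proof}

\subsection{Proof of Proposition \ref{arith}}
Let $\Gamma'\subset\Delta$ be the normal subgroup coming from the homeomorphisms which are isotopic to the identity on $C$. By the Birman exact sequence, these are obtained by pushing $y$ along loops in $C$. The monodromy of $V$ along a loop in $B$ is induced by such a push. Since $\pi_1(B)$ has finite index in $\pi_1(C)$, the monodromy group has finite index in $\Gamma'$.

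Let $b'$ be a curve such that $b$ and $b'$ bound an annulus containing $y$. If $t_b,t_{b'}$ are the Dehn twists, then $t_b^2t_{b'}^{-2}$ is a push of $y$. The monodromy of $M$ is $1$ along $b$ and $-1$ along $b'$, so both squares preserve $M$. The map $t_{b'}^2$ acts trivially on homology, since $M$ has no rational homology in a neighbourhood of $b'$. The map $t_b^2$ sends $a\otimes m$ to $(a\pm2b)\otimes m$. Hence $\Gamma'$ is infinite.

By Margulis' theorem \cite{Ma}, an infinite normal subgroup of a lattice in a simple group of real rank at least two has finite index. Together with Lemma \ref{slide}, this proves the proposition. \qed

\section{Thinness of the Convolution}

\begin{proposition}\label{thin}
Let $W$ be a local system on a curve $C_0$ which is expanding of index $k$. There is a number $L$ with the following property. If $C$ is a cover of $C_0$ with systole greater than $L$, and $\E$ is any family of twists on $C$, then $\E*W$ is expanding of index $2k$.
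\end{proposition}

We use the following theorem of Selgrade \cite{Sel} and Sacker and Sell \cite{SS}. It applies over the geodesic flow of a closed hyperbolic surface, since the periodic orbits of that flow are dense.

\begin{theorem}\label{selgrade}
Consider a linear flow on a vector bundle over a compact metric space, covering a chain recurrent flow. If it has no non-zero bounded orbit, then it is hyperbolic. The unstable bundle consists of the vectors whose orbits are bounded in negative time.
\end{theorem}

Put $V=\E*W$, a local system on a cover $B$ of $C$. Let $\omega$ be a rate for $W$, pulled back to $B$. We fix $x\in T^1B$ and compute the transport of $V$ along its geodesic.

\subsection{Transport of cycles}

\begin{notation}
Fix a triangulation of $C_0$ by small geodesic triangles, and pull it back to all covering surfaces. A constant is called {\it uniform} if it depends only on $C_0$, $W$, $\omega$ and this triangulation.

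A geodesic in the hyperbolic plane which avoids the vertices crosses a sequence of distinct triangles. By taking limits, we attach to the geodesic of any $x$ a sequence of distinct triangles $\widetilde F_j$ ($j\in\Z$) and non-decreasing times $t_j$, with $t_0=0$. Consecutive triangles share an edge, and the geodesic is in $\widetilde F_j$ at time $t_j$. The gaps $t_{j+1}-t_j$, and the number of $t_j$ in any unit interval, are uniformly bounded. Put $\omega_j=\omega(x,t_j)$. There are uniform constants $\kappa$ and $\theta<1$ such that
\begin{equation}\label{growth}
\omega_i\leq\kappa\,\theta^{j-i}\omega_j\qquad(i\leq j).
\end{equation}
A sequence indexed by $I=\Z$ or $I=\Z_{\leq0}$ is called {\it tame} if its $j$-th term is $O(\omega_j)$.

Let $F_j$ be the image of $\widetilde F_j$ in $C$, and let $e_j$ be the common edge of $F_{j-1}$ and $F_j$. We move the puncture $y$ from the centre of $F_{j-1}$ to that of $F_j$, across $e_j$. This path stays at bounded distance from the geodesic. It avoids the vertices, so the fibres of $M=W\otimes E$ at each vertex of $C$ are identified at all stages. We measure the coefficient $c(e)$ of a simplicial $1$-chain $c$ on an edge $e$ at a fixed end point of $e$. The normed space of $1$-chains is then independent of $j$.

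At stage $j$, let $Z_j$ be the space of cycles. Let $N_j$ be the span of the boundaries of the triangles other than $F_j$, with coefficients in $M$. The fibre of $V$ at this stage is $V_j=Z_j/N_j$.
\end{notation}

In passing from stage $j-1$ to stage $j$, the transport of $M$ along $e_j$ changes sign, and that along the other edges is unchanged. For a coefficient $m$ on $e_j$, let $D_jm$ be the boundary of $F_j$ at stage $j-1$ whose coefficient on $e_j$ is $m$. The maps $D_j$ are uniformly bounded, because $E$ is orthogonal. For $c\in Z_{j-1}$ put
\[T_jc=c-D_j(c(e_j)).\]
This cycle is homologous to $c$ and does not involve $e_j$. It therefore lies in $Z_j$, and $T_j$ induces the parallel transport $V_{j-1}\ra V_j$.

The map $T_j$ kills the boundaries of $F_j$, and fixes the boundaries of the triangles other than $F_{j-1},F_j$. So if $n\in N_i$ is written as a sum of boundaries of triangles, then $T_j\cdots T_{i+1}n$ is a partial sum. There are only finitely many positions of $y$ and systems of $O_2(\Z)$-valued transports along the edges of $C$. Hence
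\begin{equation}\label{bounded}
|T_j\cdots T_{i+1}n|\leq\kappa_C|n|\qquad(n\in N_i,\ i\leq j),
\end{equation}
where $\kappa_C$ may depend on $C$.

Let $\mathcal V(I)$ be the space of tame parallel sequences $v_j\in V_j$, $j\in I$. Let $\mathcal Z(I)$ be the space of tame sequences $c_j\in Z_j$ with $c_j=T_jc_{j-1}$.

\begin{lemma}\label{lift}
The map $\mathcal Z(I)\ra\mathcal V(I)$ is surjective.
\end{lemma}

\begin{proof}
Represent $(v_j)$ by a tame sequence of cycles $(z_j)$. Then $n_j=T_jz_{j-1}-z_j$ lies in $N_j$, and $(n_j)$ is tame. By (\ref{growth}) and (\ref{bounded}), the series
\[c_j=z_j+\sum_{i\leq j}T_j\cdots T_{i+1}n_i\]
converges and defines a tame sequence. It represents $(v_j)$ and satisfies $c_j=T_jc_{j-1}$.
\end{proof}

\begin{lemma}\label{recursion}
The formula $m_j=c_{j-1}(e_j)$ identifies $\mathcal Z(I)$ with the space of tame solutions of
\begin{equation}\label{delay}
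m_j=-\sum_{i<j}(D_im_i)(e_j)\qquad(j\in I).
\end{equation}
\end{lemma}

\begin{proof}
A tame sequence tends to zero as $j\ra-\infty$. So if $(c_j)\in\mathcal Z(I)$, then $c_j=-\sum_{i\leq j}D_im_i$. This gives (\ref{delay}) and shows that the map is injective.

Conversely, given a tame solution, define chains $c_j$ by this sum. They form a tame sequence, and (\ref{delay}) says that $c_{j-1}(e_j)=m_j$. Hence $c_j(e_j)=0$. If $\partial_j$ is the boundary operator at stage $j$, we get
\[\partial_jc_j=\partial_{j-1}c_j=\partial_{j-1}c_{j-1}.\]
This common value tends to zero as $j\ra-\infty$, so it is zero. Thus $c_j\in Z_j$ and $c_j=T_jc_{j-1}$.
\end{proof}

\begin{lemma}\label{perron}
If the systole of $C$ exceeds a uniform constant $L$, then $\mathcal Z(\Z)=0$ and $\dim\mathcal Z(\Z_{\leq0})=2k$.
\end{lemma}

\begin{proof}
We use Perron's method. Give tame sequences the norm $\sup|m_j|/\omega_j$. Write (\ref{delay}) as
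\[m_j-A_jm_{j-1}=(\mathcal Rm)_j,\]
where $A_jm_{j-1}$ is the term $i=j-1$ and $\mathcal R$ collects the other terms.

The map $A_j$ is the transport of $W$ across $F_{j-1}$, tensored with an orthogonal $2\times2$ matrix. It preserves the splitting $(W^u\otimes\R^2)\oplus(W^s\otimes\R^2)$, transported from the geodesic. Products of the $A_j$ satisfy the estimates in the definition of an expanding system, with uniform constants.

Consider the equation $m_j-A_jm_{j-1}=r_j$, with $r$ tame. The stable component of a tame solution is necessarily
\[m_j^s=\sum_{i\leq j}A_j\cdots A_{i+1}r_i^s.\]
If $I=\Z$, the unstable component is necessarily
\[m_j^u=-\sum_{i>j}(A_i\cdots A_{j+1})^{-1}r_i^u.\]
Both series converge geometrically and give a solution. If $I=\Z_{\leq0}$, the second sum stops at $i=0$, and one adds $(A_0\cdots A_{j+1})^{-1}m_0^u$ with $m_0^u$ arbitrary. Thus the operator $m\mapsto r$ is invertible when $I=\Z$, and the operator $m\mapsto(r,m_0^u)$ is invertible when $I=\Z_{\leq0}$. The inverses are uniformly bounded, and $m_0^u$ ranges over a space of dimension $2k$.

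It is now enough to show that $\|\mathcal R\|$ is small when the systole is large. A term with $i<j-1$ can be non-zero only if $e_j$ is an edge of $F_i$, that is, if $F_i$ equals $F_{j-1}$ or $F_j$. The lifts of these triangles are distinct, so they differ by a non-trivial element of $\pi_1(C)$. Hence $j-i$ is at least a uniform positive multiple of the systole. By (\ref{growth}), $\|\mathcal R\|$ is exponentially small in the systole, with uniform constants.
\end{proof}

\subsection{Proof of Proposition \ref{thin}}
By Lemmas \ref{lift} and \ref{perron}, $\mathcal V(\Z)=0$ for every $x$. So the flow $\omega^{-1}\tau_t$ on $V$ has no non-zero bounded orbit. By Theorem \ref{selgrade} it is hyperbolic, and its unstable space at $x$ is $\mathcal V(\Z_{\leq0})$.

Suppose that $(c_j)\in\mathcal Z(\Z_{\leq0})$ maps to zero in this space. Then $c_0\in N_0$, and by (\ref{bounded}) the sequence extends to an element of $\mathcal Z(\Z)=0$. Therefore the unstable space is isomorphic to $\mathcal Z(\Z_{\leq0})$, and has dimension $2k$. \qed

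\section{Systoles of Conjugate Curves}

We give $\Gal(\Qb/\Q)$ its Haar probability measure.

\begin{proposition}\label{systole}
Let $C_0$ be a curve of genus at least three. Let $P\subset C_0$ be an embedded pair of pants such that $H_1(P,\Q)\ra H_1(C_0,\Q)$ is injective. Given $L$ and $\delta>0$, there is a cover $C$ of $C_0$ to which $P$ lifts homeomorphically, and such that $C^\sigma$ has systole greater than $L$ for all $\sigma$ in a set of measure greater than $1-\delta$.
\end{proposition}

\subsection{Leading terms}

\begin{notation}
Put $\Pi=\pi_1(C_0)$. Fix a prime $\ell$, and put $H=H_1(C_0,\Q_\ell)$. The image $H_P$ of the homology of $P$ is an isotropic plane in $H$, defined over $\Q$. Choose a number field $K_0$ over which $C_0$ and a base point are defined. Then $\mathcal G=\Gal(\Qb/K_0)$ acts on the profinite completion $\widehat\Pi$. After enlarging $K_0$, the Zariski closure $G_\ell$ of its image in $GL(H)$ is connected.

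The group $\Pi$ is residually nilpotent \cite{Ba}. By \cite{Lbt}, the graded Lie ring of its lower central series is torsion free, and has the single defining relation $\sum[x_i,y_i]=0$ in a symplectic basis. Let $\mathfrak L$ be this Lie ring tensored with $\Q_\ell$. An element of $\widehat\Pi$ with non-trivial image in the pro-$\ell$ completion has a non-zero homogeneous {\it leading term} in $\mathfrak L$. This applies to every non-trivial element of $\Pi$. The leading term is invariant under conjugation and equivariant under $\mathcal G$, which acts on $\mathfrak L$ through $G_\ell$.

For a subspace $H'\subset H$, let $\mathfrak L(H')$ be the subalgebra which it generates. If $H'\neq H$, then $\mathfrak L(H')$ is free on $H'$. To see this, choose the symplectic basis so that $H'$ lies in the span of the vectors other than $x_1$. The words not containing $x_1y_1$ form a basis of the enveloping algebra, so the tensor algebra of $H'$ injects into it.

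In particular $\mathfrak L(H_P)$ is free. It follows that the leading term of an element of the closure $\overline\Lambda$ of $\Lambda=\pi_1(P)$ in $\widehat\Pi$ lies in $\mathfrak L(H_P)$, whenever it is defined.
\end{notation}

\begin{lemma}\label{null}
Let $\gamma\in\widehat\Pi$ have non-trivial image in the pro-$\ell$ completion. Then the set of $s\in\mathcal G$ such that $s^{-1}(\gamma)$ is conjugate into $\overline\Lambda$ has measure zero.
\end{lemma}

\begin{proof}
Let $\xi$ be the leading term of $\gamma$. The condition implies that $s^{-1}\xi\in\mathfrak L(H_P)$. The latter defines a closed subvariety of $G_\ell$. As $G_\ell$ is connected, the preimage in $\mathcal G$ of a proper closed subvariety has measure zero. So we may suppose, for a contradiction, that $\xi\in\mathfrak L(gH_P)$ for all $g\in G_\ell(\Q_\ell)$.

Regard $\xi$ as a tensor on $H_P$. Let $H_\xi\neq0$ be the smallest subspace of $H_P$ whose tensor algebra contains it. The space $H_P+gH_P$ has dimension at most four, and so is a proper subspace of $H$. Working in its tensor algebra, we find that $H_\xi\subset gH_P$ for all $g$. Hence the largest $\mathcal G$-stable subspace $H_0$ of $H_P$ is non-zero.

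Let $J$ be the Jacobian of $C_0$, and let $\mathcal A$ be the commutant of $\End_{K_0}(J)$ in $\End H_1(C_0,\Q)$. By Faltings' theorem \cite{Fa}, the image of $\mathcal G$ spans $\mathcal A\otimes\Q_\ell$. Therefore
\[H_0=\{v\in H:\mathcal Av\subset H_P\}.\]
This subspace is defined over $\Q$ and stable under $\mathcal A$. The algebra $\mathcal A\otimes\R$ contains the complex structure of $J$, so the real form of $H_0$ is a complex subspace. By the Riemann bilinear relations, a non-zero complex subspace is not isotropic. This contradicts $H_0\subset H_P$.
\end{proof}

\subsection{Proof of Proposition \ref{systole}}
Write $\sigma=\tau s$, where $s\in\mathcal G$ and $\tau$ lies in a finite set of coset representatives. Each $\tau$ identifies $\widehat\Pi$ with the profinite fundamental group of $C_0^\tau$. The curves $C_0^\tau$ have finitely many closed geodesics of length at most $L$, including the non-primitive ones. These give elements $\gamma_1,\dots,\gamma_r\in\widehat\Pi$, and Lemma \ref{null} applies to each of them.

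Choose a decreasing sequence of open subgroups $\Pi_n\subset\widehat\Pi$ with intersection $\overline\Lambda$, and let $C_n$ be the corresponding covers. The pair of pants lifts to each $C_n$. If $C_n^{\tau s}$ has systole at most $L$, then $s$ belongs to
\[Y_n=\{s\in\mathcal G:\text{some }s^{-1}(\gamma_i)\text{ is conjugate into }\Pi_n\}.\]
The sets $Y_n$ are closed and decreasing. Conjugacy classes in $\widehat\Pi$ are compact. So if $s$ lies in every $Y_n$, then some $s^{-1}(\gamma_i)$ is conjugate into $\overline\Lambda$. By Lemma \ref{null}, the measure of $Y_n$ tends to zero. We take $C=C_n$ with $n$ large. \qed

\section{A Local System on a Shimura Curve}\label{shimura}

In this section $U$ is a lift to $SL_2(\R)$ of the uniformising representation of a curve $C$, and $E$ is a twist at $y$, extended to a family $\E$ over $B$. We write $V$ for $\E*U$, and also for its fibre $H_1(C-y,U\otimes E)$. It carries a symmetric form.

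\subsection{A pair of pants}

\begin{notation}
Let $P\subset C$ be an incompressible pair of pants containing $y$. The group $\pi_1(P-y)$ is free on loops $a,t,b$, where $t$ encircles $y$ and the three boundary curves are $a$, $b$ and $atb$. Suppose that on $P-y$ the real local system $E$ is an orthogonal sum $\chi_1\oplus\chi_2$ of systems of rank one. The monodromy of $U$ along the boundary curves is hyperbolic, so $U\otimes E$ has no homology on them. We get an orthogonal decomposition
\[V=V_{\chi_1}\oplus V_{\chi_2}\oplus H_1(C-P,U\otimes E),\qquad V_\chi=H_1(P-y,U\otimes\chi).\]
Each $V_\chi$ is non-degenerate of dimension four. For a given $\chi$, we also write $a,b\in SL_2(\R)$ for the monodromies of $U\otimes\chi$. Choose complex numbers $\xi,\eta,\zeta$ with
\begin{equation}\label{traces}
\xi^2=2-\tr a,\qquad\eta^2=2-\tr b,\qquad\zeta^2=2+\tr ab.
\end{equation}
For a hyperbolic pair of pants, the traces of $a,b,ab$ have modulus greater than two and their product is negative \cite{Go}. Hence $\xi\eta\zeta$ is non-zero and purely imaginary.
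\end{notation}

\begin{lemma}\label{pants}
There are free generators $\alpha,\beta$ of $\pi_1(P)$ and, for each of the two $\chi$, representations $\rho_\chi^\pm:\pi_1(P)\ra SL_2(\C)$ whose traces at $\alpha,\beta,\alpha\beta$ are $(\xi,\eta,\pm\zeta)$, with the following property. A subgroup of finite index in $\pi_1(P)\cap\pi_1(B)$ acts on each $V_\chi\otimes\C$ by $\rho_\chi^+\otimes\rho_\chi^-$, and acts trivially on the third summand.
\end{lemma}

\begin{proof}
Let $P_B$ be the component of the preimage of $P$ in $B$ which contains the base point. Regard $P$ as a plane domain with coordinate $z$ and outer boundary $atb$. On $P_B\times P$, the tensor product of $\E$ with the local system of $\sqrt{z-z(y)}$ extends across the graph. This extension, and the restriction of $\E$ to $P_B\times(C-P)$, have finite monodromy. After $P_B$ is replaced by a finite cover, both are pulled back from the second factor.

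The monodromy is then trivial on the third summand. On
\[V_\chi=H^1(\langle a,t,b\rangle,\R^2),\qquad t\text{ acting by }-1,\]
it is the usual action of the braids which move $y$. These braids are freely generated by two automorphisms. The first conjugates $a,t$ by $at$ and fixes $b$. The second conjugates $t,b$ by $tb$ and fixes $a$.

Each class is represented by a unique cocycle vanishing on $t$. Let $u,v$ be its values on $a,b$. The two automorphisms transform it into the cocycles whose values on $(a,t,b)$ are
\[((1-2a)u,\ 2u,\ v)\qquad\text{and}\qquad(u,\ -2v,\ -v).\]
Correcting these by coboundaries, we obtain the middle convolution matrices of \cite{DR}:
\[\Phi(u,v)=(-au,\ v+(b-1)u),\qquad\Psi(u,v)=(u+(1-a)v,\ -bv).\]
Both have determinant one and preserve the form. They may therefore be written as $\Phi=g^+\otimes g^-$ and $\Psi=h^+\otimes h^-$, with $g^\pm,h^\pm\in SL_2(\C)$.

Since $\Phi$ and $\Psi$ have the eigenvalue $1$, we have $\tr g^+=\tr g^-$ and $\tr h^+=\tr h^-$. Since $\Phi\Psi(av,v)=-(av,v)$, we have $\tr g^+h^+=-\tr g^-h^-$. Finally,
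\[\tr\Phi=2-\tr a,\qquad\tr\Psi=2-\tr b,\qquad\tr\Phi\Psi=-2-\tr ab.\]
We may change the signs of both $g^\pm$ or of both $h^\pm$, and we may interchange the two factors. This gives the stated traces.
\end{proof}

\subsection{The Zariski closure}
The monodromy of a twist modulo $\pm1$ is a homomorphism on $\pi_1(C)$. Call the twist {\it standard} if, for some standard generators $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$, this homomorphism sends $\alpha_1,\beta_1$ to $\pm d_1,\pm d_2$ and is trivial on the other generators.

\begin{lemma}\label{dense}
If $E$ is standard, then the identity component of the Zariski closure of the monodromy of $V$ is $SO(V)$.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the complex Lie algebra of the Zariski closure. Represent the generators by simple loops at $y$ which cut $C$ into a polygon. Take $\gamma\in\{\alpha_1,\beta_1\}$ and any generator $\gamma'\notin\{\alpha_1,\beta_1\}$. A neighbourhood of $\gamma\cup\gamma'$ is a pair of pants. On it $E$ splits according to the two eigenlines $e\subset\R^2$ of the monodromy along $\gamma$. Write $V(\gamma,\gamma',e)$ for the corresponding four dimensional spaces.

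Lemma \ref{pants} gives four representations of the group of this pair of pants in $PSL_2(\C)$. Each is irreducible, since the trace
\[\xi^2+\eta^2+\zeta^2\mp\xi\eta\zeta-2\]
of the commutator is not real. The image is infinite since $\xi^2\notin[0,4]$, and is not dihedral since $\xi\eta\neq0$. So each image is Zariski dense. No two of the representations are conjugate. Indeed, the product of the three traces separates $\rho_\chi^+$ from $\rho_\chi^-$; and $\xi^2$ separates the two characters $\chi$, because they have opposite values on the boundary curve $a$ parallel to $\gamma$. By Goursat's lemma, $\mathfrak g$ contains $\mathfrak{so}(V(\gamma,\gamma',e))$ for each $e$.

It follows that a $\mathfrak g$-stable subspace of $V\otimes\C$ either contains $V(\gamma,\gamma',e)$ or is orthogonal to it. These spaces span $V$, since Borel--Moore homology is spanned by classes carried by the generating loops.

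The spaces $V(\gamma,\gamma',e)$ and $V(\gamma,\gamma'',e)$ share a non-degenerate plane, which comes from a punctured annulus around $\gamma$. The homology of a punctured annulus around $\gamma'$ has the form $Q\otimes\R^2$, with $Q$ a non-degenerate plane. The spaces $V(\alpha_1,\gamma',e)$ and $V(\beta_1,\gamma',e')$ contain $Q\otimes e$ and $Q\otimes e'$. These are not orthogonal, since no eigenline of $d_1$ is orthogonal to an eigenline of $d_2$. Thus a non-zero stable subspace contains all the $V(\gamma,\gamma',e)$, and $\mathfrak g$ acts irreducibly.

An irreducible subalgebra of $\mathfrak{so}(V)$ is semisimple, and $\mathfrak g$ contains a conjugate of $\mathrm{diag}(1,0,\dots,0,-1)$. By a theorem of Kostant \cite[Theorem 1.2]{Ka1}, an irreducible semisimple algebra containing such an element is $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$. Hence $\mathfrak g=\mathfrak{so}(V)\otimes\C$.
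\end{proof}

\subsection{A relation}
The passage to the modular group in the next proof is also used in the study of the diagonal slice in \cite{STY}.

\begin{lemma}\label{relation}
There is a non-trivial word in two letters which takes the value $\pm1$ at every pair $g,h\in SL_2(\C)$ with $(\tr g)^2=(\tr h)^2=(\tr gh)^2=-1$.
\end{lemma}

\begin{proof}
After changes of sign, and possibly complex conjugation, the three traces are $(i,i,i)$. The commutator then has trace $-5+i$. So the pair is irreducible, and is determined up to conjugacy. It is enough to find a relation for one such pair.

Let $\tau^2=1+i$. Choose $l,m\in SL_2(\C)$ with $\tr l=\tr m=\tau$ and $\tr lm=i$. All the traces below are computed from $\tr uv+\tr u^{-1}v=\tr u\tr v$. We have $\tr l^{-1}m=1$ and $\tr lm^{-1}l=0$, so these elements have orders three and two in $PSL_2(\C)$. Hence there is a homomorphism $\Theta:PSL_2(\Z)\ra PSL_2(\C)$ with
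\[\Theta\begin{pmatrix}1&1\\0&1\end{pmatrix}=l,\qquad\Theta\begin{pmatrix}1&0\\1&1\end{pmatrix}=m.\]
Put $p=l^2m^2$ and $q=l^2m$. Then
\begin{align*}
\tr q&=\tau(i-1),\\
\tr p&=\tau\tr q-(\tau^2-2)=-1-i,\\
\tr pq&=\tr p\tr q-\tau=\tau,\\
\tr pq^2&=\tr pq\tr q-\tr p=i-1,\\
\tr pqpq^2&=\tr pq\tr pq^2-\tr q=0.
\end{align*}
Thus $pqpq^2$ has order two in $PSL_2(\C)$. It is a positive word in $l,m$, so it is the image of an element of infinite order in $PSL_2(\Z)$. The kernel of $\Theta$ is therefore infinite, and it meets the commutator subgroup non-trivially, since that subgroup has index six. The commutator subgroup is freely generated by two elements with images $g=lm$ and $h=(ml)^{-1}$. These satisfy $\tr g=\tr h=i$ and $\tr gh=i^2-\tr p=i$.
\end{proof}

\subsection{The curve}

\begin{notation}
Choose $a,b\in SL_2(\R)$ with
\[\tr a=\tr b=3,\qquad\tr ab=-3.\]
They freely generate a discrete group $\Lambda$ whose convex core is a pair of pants $P$, with boundary curves $a,b,ab$ \cite{Go}. The elements $1,a,b,ab$ span an order in an indefinite quaternion algebra $D$ over $\Q$. The elements $2a-3$ and $ab-ba$ anticommute, and their squares are $5$ and $50$. So $D=(5,2)_\Q$, which is ramified at $5$.

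Let $\mathcal O$ be a maximal order containing $a,b$. Its group $\mathcal O^1$ of units of norm one is a cocompact lattice in $SL_2(\R)$. The quotient of the upper half plane by $\mathcal O^1$ is the moduli stack $\mathcal M$ of abelian surfaces with an action of $\mathcal O$. This stack and its universal family are defined over $\Q$ (see \cite[Chapter 43]{Vo}).
\end{notation}

\begin{lemma}\label{base}
There is a curve $C_0$ of genus at least three, finite and \'etale over $\mathcal M$, in which $P$ embeds, and such that $\Lambda$ is a retract of $\pi_1(C_0)$.
\end{lemma}

\begin{proof}
By Scott's theorem, finitely generated subgroups of $\mathcal O^1$ are separable. So the closure of $\Lambda$ in the profinite completion is a free profinite group, and is torsion free. The non-trivial torsion elements of $\mathcal O^1$ lie in finitely many conjugacy classes of the completion, and these classes are compact. Hence some open subgroup containing $\Lambda$ avoids them. This gives a torsion free subgroup of finite index in $\mathcal O^1$ which contains $\Lambda$.

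By Scott's theorem again, we may shrink this subgroup so that $P$ embeds and the genus is at least three. Finally, a finitely generated subgroup of a surface group is a retract of a subgroup of finite index (\cite{Sc}, \cite{LR}).
\end{proof}

\begin{proposition}\label{seed}
Let $\delta>0$. There exist a geometric local system $W_1$ of weight $4$ on a curve, and a set $\Sigma\subset\Gal(\Qb/\Q)$ of measure greater than $1-\delta$, such that $W_1$ is strongly irreducible and not faithful, while $W_1^\sigma$ is expanding for every $\sigma\in\Sigma$.
\end{proposition}

\begin{proof}
Let $W_0$ be the first cohomology of the universal abelian surface over $C_0$. It is geometric, the projector being a polynomial in multiplication by $2$. We have $W_0\otimes\R=U\otimes\R^2$, with the algebra of endomorphisms acting on the second factor. Each conjugate $C_0^\sigma$ is again finite and \'etale over $\mathcal M$. Hence $W_0^\sigma\otimes\R=U_\sigma\otimes\R^2$, where $U_\sigma$ uniformises $C_0^\sigma$.

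There are finitely many pairs $(C_0^\sigma,U_\sigma)$. Choose $L$ so that Proposition \ref{thin} holds for all of them. Let $C$ be the cover given by Proposition \ref{systole} for $L$ and $\delta$. Let $\Sigma$ be the set of $\sigma$ for which $C^\sigma$ has systole greater than $L$.

The group $\Lambda$ is a retract of $\pi_1(C)$, so $a,b$ are independent in $H_1(C,\Z/2)$. Consequently $C-P$ is connected. It has positive genus, and so contains a one-holed torus. Take $y\in P$ and a standard twist $E$ whose generators $\alpha_1,\beta_1$ come from this torus. On $P-y$ it has the form $\chi\oplus\chi$. After tensoring $E$ with a quadratic character of $\pi_1(C)$, we may assume that $\chi(a)=\chi(b)=1$. Extend $E$ to a family $\E$.

By (\ref{traces}) we now have $\xi^2=\eta^2=\zeta^2=-1$. By Lemmas \ref{pants} and \ref{relation}, a power of some non-trivial element of $\pi_1(P)$ acts trivially on $V=\E*U$. So $V$ is not faithful. By Lemma \ref{dense}, $\wedge^2V$ is strongly irreducible, as $\dim V>4$. For $\sigma\in\Sigma$, the system $\E^\sigma*U_\sigma$ is expanding of index two by Proposition \ref{thin}. Its exterior square is expanding by Lemma \ref{expanding}.

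It remains to realise the exterior square over $\Q$. The system $\E*W_0$ is geometric of weight two, its real form is $V\otimes\R^2$, and $D$ acts on it by algebraic cycles. Let $W_1$ be the part of its symmetric square fixed by the elements of norm one in $D$. The projector of $\R^2\otimes\R^2$ onto $\wedge^2\R^2$ belongs to $D\otimes D$. Hence $W_1$ is geometric of weight four, and
\[W_1\otimes\R=\wedge^2(\E*U),\qquad W_1^\sigma\otimes\R=\wedge^2(\E^\sigma*U_\sigma).\qedhere\]
\end{proof}

\section{Proof of the Main Theorem}

Fix $W_1$ and $\Sigma$ as in Proposition \ref{seed}. Call a geometric local system $W$ on a curve {\it admissible} if it is strongly irreducible and not faithful, and $W^\sigma$ is expanding for all $\sigma\in\Sigma$.

\begin{lemma}\label{step}
If there is an admissible system of weight $w$, then there is an admissible system $V$ of weight $w+1$ whose monodromy group is commensurable with $G(\Z)$. Here $G$ is $Sp(V)$ or $SO(V)$, and has $\Q$-rank at least two.
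\end{lemma}

\begin{proof}
Let $W$ be admissible on a curve $C_0$. The pair $(C_0,W)$ is defined over a number field, so it has finitely many conjugates. Choose $L$ so that Proposition \ref{thin} holds for $W^\sigma$ for all $\sigma\in\Sigma$.

Let $C$ be the cover of $C_0$ defined by the intersection of all subgroups of index at most $n$ in $\pi_1(C_0)$. Each $C^\sigma\ra C_0^\sigma$ has the same description. By residual finiteness, every $C^\sigma$ has systole greater than $L$ when $n$ is large. For large $n$, the curve $C$ also covers the curve $C_1$ of Proposition \ref{arith}.

Let $\E$ be the family of twists on $C$ given by that proposition, and put $V=\E*W$. By Lemma \ref{geometric}, $V$ is geometric of weight $w+1$. Its monodromy group is commensurable with $G(\Z)$, so $V$ is strongly irreducible. It is not faithful, since a lattice in $G(\R)$ has property (T) and a surface group does not. For $\sigma\in\Sigma$, the system $V^\sigma=\E^\sigma*W^\sigma$ is expanding by Proposition \ref{thin}.
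\end{proof}

Apply Lemma \ref{step} to $W_1$. This gives a system of weight $5$ and symplectic type. A second application gives a system of weight $6$ and orthogonal type. Let $V$ be either of them, and let $K$ be a number field over which its base $B$, its family and its cycle are defined.

Part (2) of Theorem \ref{main} holds by construction, and part (1) follows from Lemma \ref{compare}. The restrictions to $K$ of the elements of $\Sigma$ give more than $(1-\delta)[K:\Q]$ embeddings. For each of these, $V^\sigma$ is expanding, and hence faithful and Anosov. The group $\Gamma^\sigma$ is then isomorphic to $\pi_1(B^\sigma)$, so it has infinite abelianisation. By part (1), the identity component of its Zariski closure is absolutely almost simple and has real rank at least two. The arithmetic subgroups of the Zariski closure therefore have property (T), and $\Gamma^\sigma$ is not one of them. This proves part (3). \qed

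\end{document}
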